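\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Om}{\Omega}
\newcommand{\Dom}{\partial\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Hyperconvexity of pseudoconvex domains with continuous boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every bounded pseudoconvex domain in $\CC^n$ whose boundary is locally the graph of a continuous function is hyperconvex. We also determine when a H\"older boundary guarantees an exhaustion function that decays like a power of the distance to the boundary. It does for $n\le2$. For $n\ge3$, no modulus of continuity weaker than the Lipschitz one is enough.
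\end{abstract}

\maketitle

\section{Introduction}

A bounded domain $\Om\subset\CC^n$ is \emph{hyperconvex} if it carries a continuous negative plurisubharmonic function that tends to $0$ at $\Dom$. This is the counterpart in several variables of regularity for the Dirichlet problem, and it is the standing hypothesis in much of pluripotential theory. Hyperconvex domains are pseudoconvex. The Hartogs triangle $\{|z|<|w|<1\}$ shows that the converse fails, so one asks how much boundary regularity is needed to restore it.

Diederich and Forn\ae ss \cite{DF1} proved in 1977 that a $C^2$ boundary is enough. The assumption was weakened to $C^1$ by Kerzman and Rosay \cite{KR}, to Lipschitz by Demailly \cite{De}, to log-Lipschitz by Avelin, Hed and Persson \cite{AHP}, and to H\"older by Chen \cite{C21}. Whether a continuous boundary suffices has remained open; see \cite[Problem 1.6.22]{C26}.

The rate at which the exhaustion function vanishes also matters, since it controls the Bergman kernel and the Bergman distance \cite{C17,CX}. A power of the distance to the boundary was obtained for $C^2$ domains in \cite{DF1}, and for Lipschitz domains by Harrington \cite{Ha}. As far as we know, it was undecided whether a power rate holds for H\"older domains in any dimension $n\ge2$.

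We answer both questions. The method is modelled on the analysis of the Walk on Spheres by Binder and Braverman \cite{BB}. They build a subharmonic function with prescribed boundary growth on a rough domain as the \emph{envelope of the potentials of all admissible charges placed in the complement}. They estimate this envelope by \emph{amalgamation}, which improves a competitor near one point while keeping it admissible. We use both ideas, though none of the theorems of \cite{BB}. Our potentials are the classical barriers $\re\la^{1/3}$ of the slit plane.

\subsection{Domains with continuous boundary}

Write $\de(p)=\dist(p,\Dom)$ for $p\in\CC^n$. Recall that $\Om$ is pseudoconvex if and only if $-\log\de$ is plurisubharmonic in $\Om$. A \emph{modulus} is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(t)>0$ for $t>0$. By concavity, $t\le\omega(t)/\omega(1)$ for $t\le 1$.

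\begin{definition}\label{def:graph}
A bounded domain $\Om$ has \emph{continuous boundary} if for every $a\in\Dom$ there are a ball $B$ centered at $a$, a unit vector $v$, and a continuous function $g$ such that
$$\Om\cap B=\{x+tv\in B:\ x\in v^\perp,\ t<g(x)\}.$$
Here $t$ is real and $v^\perp$ is the real orthogonal complement of $v$. The boundary \emph{has modulus $\omega$} if one can always take $|g(x)-g(x')|\le C\omega(|x-x'|)$. It is \emph{H\"older} if it has modulus $t^\beta$ for some $0<\beta\le1$.
\end{definition}

By compactness, every continuous boundary has some modulus.

\subsection{Results}

\begin{theorem}\label{thm:main}
Every bounded pseudoconvex domain in $\CC^n$ with continuous boundary is hyperconvex.
\end{theorem}

Following \cite{C17}, the \emph{hyperconvexity index} $\alpha(\Om)$ is the supremum of the $\eta\ge0$ for which some negative plurisubharmonic function $u$ on $\Om$ satisfies $-u\le C\de^\eta$. On a hyperconvex domain it makes no difference whether $u$ is required to be continuous. Indeed, one can replace $u$ by the relative extremal function of a closed ball, which is continuous \cite[\S4.5]{Kl}.

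\begin{theorem}\label{thm:rate}
For bounded pseudoconvex domains $\Om\subset\CC^n$ with H\"older boundary, the index behaves as follows.
\begin{center}
\begin{tabular}{|l|l|}
\hline
 & Hyperconvexity index\\
\hline\hline
$n\le2$ & $\alpha(\Om)>0$ for every $\Om$\\
\hline
$n\ge3$ & $\alpha(\Om)=0$ for some $\Om$\\
\hline
\end{tabular}
\end{center}
More precisely, let $n\ge3$ and let $\omega$ be any modulus with $\omega(t)/t\to\infty$ as $t\to0$. Then some bounded pseudoconvex domain in $\CC^n$ has a boundary of modulus $\omega$ and index $0$.
\end{theorem}

So the Lipschitz assumption in Harrington's theorem is optimal among moduli of continuity for $n\ge3$, but not for $n=2$. Informally, the difference arises as follows. Each boundary chart controls the distance to $\Dom$ measured along one complex direction, and the distances coming from two charts need not be comparable. In $\CC^2$ the two directions span the space, and this forces the region where the distances disagree to be thin. With a third variable, that region can stretch along an analytic annulus.

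\begin{corollary}
Let $\Om\subset\CC^n$ be a bounded pseudoconvex domain with continuous boundary.
\begin{enumerate}
\item $\Om$ is taut, because every bounded hyperconvex domain is \cite{KR}.
\item The pluricomplex Green function of $\Om$ is continuous off the diagonal and, for each pole, tends to $0$ at $\Dom$, because this holds on every bounded hyperconvex domain \cite{De}.
\item If $n=2$ and $\Dom$ is H\"older, then the Bergman kernel $K_\Om(\cdot,p)$ lies in $L^q(\Om)$ for some $q>2$, and the Bergman distance from a fixed point to $p$ is at least $c|\log\de(p)|/\log|\log\de(p)|$ near $\Dom$. Both statements hold whenever $\alpha(\Om)>0$ \cite{C17}.
\end{enumerate}
\end{corollary}

Section \ref{sec:upper} introduces the local barriers and derives Theorem \ref{thm:main} and the first line of the table from two lemmas about them. These lemmas are proved in Section \ref{sec:estimates}. The examples for $n\ge3$ are built in Section \ref{sec:lower}.

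\section{Upper bounds: envelopes of potentials}\label{sec:upper}

We change signs and work with nonnegative plurisuperharmonic functions. The letter $C$ denotes constants that depend only on $\Om$ and on the chosen charts. All our envelopes are handled by the following observation.

\begin{claim}\label{cl:touch}
Let $H$ be a real-valued lower semicontinuous function on an open set. Suppose that near each point $p$ there is a plurisuperharmonic function $G\ge H$ with $G(p)=H(p)$. Then $H$ is plurisuperharmonic. If each $G$ is continuous, so is $H$.
\end{claim}

\begin{proof}
The mean of $H$ over a small circle centered at $p$ in a complex line is at most the mean of $G$, hence at most $H(p)$. If $G$ is continuous, then $H$ is also upper semicontinuous at $p$.
\end{proof}

\subsection{Construction of a local barrier}\label{sec:barrier}

Let $\Om$ be pseudoconvex with a boundary of modulus $\omega$. Take $a$, $v$, $g$ and $B=B(a,2s)$ as in Definition \ref{def:graph}, with $s\le1$. If $p=x+tv\in B(a,s)$, then a boundary point nearest to $p$ lies in $B$, and so on the graph of $g$. Comparing $p$ with this point gives
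\begin{equation}\label{eq:depth}
|g(x)-t|\le C\omega(\de(p)).
\end{equation}
Choose a ball $U\subset B(a,s)$ centered at $a$ on which $|g(x)-t|<s/8$. For $p\in\Om\cap U$ put
$$K_p=\{\la\in\CC:\ |\la|\le s,\ p+\la v\notin\Om\},\qquad d(p)=\min_{\la\in K_p}|\la|.$$
The compact set $K_p$ contains $g(x)-t$. Hence $d(p)<s/8$ and $\de(p)\le d(p)\le C\omega(\de(p))$.

Moving in the direction $-v$ within $B$ never leads out of $\Om$. Therefore
\begin{equation}\label{eq:slit}
K_p\cap(-\infty,0]=\emptyset.
\end{equation}
On $\CC\setminus(-\infty,0]$ the principal cube root is holomorphic and satisfies
$$\tfrac12|\la|^{1/3}\le\re\la^{1/3}\le|\la|^{1/3}.$$
We define the \emph{barrier} of the chart as the envelope
\begin{equation}\label{eq:h}
h(p)=\min_{\la\in K_p}\re\la^{1/3},\qquad p\in\Om\cap U.
\end{equation}
Then $0<h<1$ and
\begin{equation}\label{eq:size}
\tfrac12\de^{1/3}\le\tfrac12d^{1/3}\le h\le d^{1/3}\le C\omega(\de)^{1/3}.
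\end{equation}
Every minimizer $\la$ in \eqref{eq:h} satisfies
\begin{equation}\label{eq:min}
|\la|\le8h(p)^3\le8d(p)<s.
\end{equation}

\begin{lemma}\label{lem:barrier}
The barrier $h$ is continuous and plurisuperharmonic on $\Om\cap U$.
\end{lemma}

The proof is in Section \ref{sec:psh}. By \eqref{eq:size}, a H\"older domain has local barriers with power decay in every dimension. The failure of the power rate for $n\ge3$ is therefore a global phenomenon.

\subsection{Gluing the barriers}\label{sec:glue}

Choose finitely many balls $U_j=B(a_j,4r_j)$ as above, all missing some fixed point of $\Om$, so that the balls $V_j'=B(a_j,r_j)$ cover $\Dom$. Put $V_j=B(a_j,3r_j)$ and $r=\min_jr_j$. Let $v_j,g_j,d_j,h_j$ be the objects attached to the $j$-th chart.

The next lemma is a variant of the patching arguments of \cite{KR,CM}. It will matter that the comparison \eqref{eq:compare} is needed only on the spheres $\partial V_j$.

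\begin{lemma}\label{lem:glue}
Let $H_j\ge0$ be bounded plurisuperharmonic functions on $\Om\cap U_j$, with $H_j>0$ on $\Om\cap\partial V_j$. Suppose that for some $M$ and all $j,k$,
\begin{equation}\label{eq:compare}
H_k\le MH_j\quad\text{on }\Om\cap V_k'\cap\partial V_j.
\end{equation}
Then there are $\eta>0$ and a positive bounded plurisuperharmonic function $H$ on $\Om$ such that $H\le CH_j^\eta$ on $\Om\cap V_j$ for all $j$. If the $H_j$ are continuous, so is $H$.
\end{lemma}

\begin{proof}
Take smooth functions $0\le\chi_j\le1$ on $\CC^n$ with $\chi_j=0$ on $V_j'$ and $\chi_j=1$ on $\partial V_j$. Let $\phi(p)=A(T-|p|^2)$, where $T>\sup_\Om|p|^2$ and $A>0$ is so large that each $\phi+\chi_j$ is plurisuperharmonic on $\Om$. Fix $\eta\in(0,1)$ with $M^\eta<(1+1/(AT))^{1-\eta}$, and put
$$G_j=H_j^\eta\,(\phi+\chi_j)^{1-\eta}.$$
H\"older's inequality, applied to means over circles, shows that $G_j$ is plurisuperharmonic. Since $\phi+1\ge(1+1/(AT))\phi$, assumption \eqref{eq:compare} gives $G_k<G_j$ on $\Om\cap V_k'\cap\partial V_j$.

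The set $(\Om\cap\partial V_j)\setminus\bigcup_kV_k'$ is compact, and $G_j$ is positive and lower semicontinuous on it. So there is $c>0$ such that $G_j>c$ on this set for every $j$. Define
$$H(p)=\min\bigl(\{c\}\cup\{G_j(p):\ p\in\overline{V_j}\}\bigr).$$
This function is lower semicontinuous. By the two strict inequalities above, the minimum is never attained at an index $j$ with $p\in\partial V_j$. Hence Claim \ref{cl:touch} applies. Finally, $H\ge0$, and $H=c$ at a point outside all the $U_j$. So $H>0$ by the minimum principle.
\end{proof}

\subsection{Hyperconvexity: the case of a continuous boundary}

The barriers of different charts need not be comparable. As in \cite{KR,CM}, a concave change of scale makes them so.

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
By \eqref{eq:size}, we have $h_k\le C\omega(8h_j^3)^{1/3}$ on $\Om\cap U_j\cap U_k$. So we can choose positive numbers $t_0=1$ and $t_{i+1}\le t_i/4$ such that, on every such overlap,
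$$h_j\le t_{i+1}\quad\Longrightarrow\quad h_k\le t_i.$$
Let $\theta(0)=0$ and $\theta(t_i)=2^{-i}$, and let $\theta$ be affine on each $[t_{i+1},t_i]$. Its slope there lies between $2^{-i-1}/t_i$ and $2^{-i}/t_i$. These slopes increase with $i$, so $\theta$ is continuous, increasing and concave on $[0,1]$. By Lemma \ref{lem:barrier}, the functions $H_j=\theta(h_j)$ are positive, continuous and plurisuperharmonic.

If $t_{i+1}<h_j\le t_i$ at a point of an overlap, then $H_j>2^{-i-1}$ and $H_k\le2^{-i+1}$ there. So \eqref{eq:compare} holds with $M=4$. The function $H$ from Lemma \ref{lem:glue} tends to $0$ at $\Dom$ by \eqref{eq:size}, and $-H$ is the required exhaustion.
\end{proof}

\subsection{Polynomial decay: the case $n\le2$}\label{sec:two}

The function $\theta$ can destroy the power rate. For $n\le2$ we avoid it by lowering each barrier in the middle of its chart.

For $0<R\le1$, let $\mathcal M_{k,R}$ be the class of plurisuperharmonic functions $\Psi$ on $\Om\cap U_k$ such that
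$$0\le\Psi\le\min(1,h_k/R),\qquad \Psi=\min(1,h_k/R)\ \text{ outside }B(a_k,2r_k).$$
The following amalgamation lemma says that this class detects the smallness of every other barrier.

\begin{lemma}\label{lem:amalgam}
Let $n\le2$, let $\Dom$ have modulus $t^\beta$, and put $\gamma=\beta/6$. For all $j,k$, all $p_0\in\Om\cap V_k'\cap\overline{V_j}$ and all $0<R\le1$, there is $\Psi\in\mathcal M_{k,R}$ with
$$\Psi(p_0)\le C\,\bigl(h_j(p_0)/R\bigr)^\gamma.$$
\end{lemma}

The proof is in Section \ref{sec:amalgam}.

\begin{proof}[{\bf Proof of Theorem \ref{thm:rate} for $n\le2$}]
Let $\Psi_{k,R}$ be the lower semicontinuous regularization of the infimum of the class $\mathcal M_{k,R}$. It is plurisuperharmonic, lies below every member of the class, and equals $\min(1,h_k/R)$ near $\Om\cap\partial V_k$. Put
$$H_k=\sum_{i\ge0}2^{-i\gamma/2}\,\Psi_{k,2^{-i}}.$$
The series converges uniformly, so $H_k$ is bounded and plurisuperharmonic. Keeping only the term with $h_k/2<2^{-i}\le h_k$, we get
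\begin{equation}\label{eq:below}
H_k\ge(h_k/2)^{\gamma/2}\quad\text{on }\Om\cap\partial V_k.
\end{equation}
On the other hand, Lemma \ref{lem:amalgam} gives
\begin{equation}\label{eq:above}
H_k\le\sum_{i\ge0}2^{-i\gamma/2}\min\bigl(1,C(2^ih_j)^\gamma\bigr)\le Ch_j^{\gamma/2}\quad\text{on }\Om\cap V_k'\cap\overline{V_j}.
\end{equation}
Together, \eqref{eq:below} for the index $j$ and \eqref{eq:above} give \eqref{eq:compare}. Let $H$ and $\eta$ be as in Lemma \ref{lem:glue}. By \eqref{eq:above} with $j=k$ and by \eqref{eq:size}, we have $H\le C\de^{\eta\beta\gamma/6}$ on each $\Om\cap V_k'$. On the rest of $\Om$ the distance $\de$ is bounded below. Hence $\alpha(\Om)>0$.
\end{proof}

\section{Boundary behavior of the barriers}\label{sec:estimates}

It remains to prove the two lemmas used in Section \ref{sec:upper}.

\subsection{The mean value inequality for the envelope}\label{sec:psh}

The set $K_p$ moves with $p$, so $h$ is not the infimum of a fixed family of pluriharmonic functions. This is where pseudoconvexity enters. The argument is a local form of the maximum principle for analytic set-valued functions, which goes back to Oka; see S\l odkowski \cite{Sl}. Property \eqref{eq:slit} is what allows us to apply it to a root of $\la$.

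\medskip\noindent
{\bf Lemma \ref{lem:barrier} (Section \ref{sec:barrier}):}
The barrier $h$ is continuous and plurisuperharmonic on $\Om\cap U$.

\begin{proof}
Let $p_i\to p$ in $\Om\cap U$. Every limit point of minimizers at $p_i$ lies in $K_p$, where the cube root is continuous. Hence $\liminf h(p_i)\ge h(p)$. Conversely, let $\la$ be a minimizer at $p$. For small $\ve>0$ we have $|\la+\ve|<s$ by \eqref{eq:min}, and $p+(\la+\ve)v$ lies strictly above the graph of $g$. Since $g$ is continuous, $\la+\ve\in K_{p_i}$ for large $i$. Letting $\ve\to0$ gives $\limsup h(p_i)\le h(p)$. So $h$ is continuous.

Suppose that $h$ is not plurisuperharmonic. Then there is an affine disc $p_\zeta=p+\zeta b$, $|\zeta|\le1$, in $\Om\cap U$ such that $h(p)$ is less than the mean of $h$ over the boundary circle. Approximate $h(p_\zeta)$ uniformly on that circle by the real part of a polynomial $f$. If the approximation is close and $\ve>0$ is small, then
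$$h(p_\zeta)-\re f(\zeta)-\ve|\zeta|^2$$
attains its minimum over the closed disc at an interior point $\zeta_0$. After adding an affine holomorphic function to $f$, this becomes
\begin{equation}\label{eq:support}
h(p_\zeta)\ge\re f(\zeta)+\ve|\zeta-\zeta_0|^2,\quad\text{with equality at }\zeta_0.
\end{equation}
Let $\la_0$ be a minimizer at $p_{\zeta_0}$. Adding an imaginary constant to $f$, we may assume that $f(\zeta_0)=\la_0^{1/3}$.

By \eqref{eq:slit} and \eqref{eq:min}, the number $f(\zeta_0)$ lies in the open sector
$$\{\xi:\ 0<|\xi|<s^{1/3},\ |\arg\xi|<\pi/3\}.$$
Choose a small closed disc $\Delta$ centered at $\zeta_0$ and a number $t_0>0$ such that $f(\zeta)-t$ stays in this sector for $\zeta\in\Delta$ and $0\le t\le t_0$. Consider the analytic discs
$$\Phi_t(\zeta)=p_\zeta+(f(\zeta)-t)^3\,v,\qquad\zeta\in\Delta.$$
The principal cube root of $(f(\zeta)-t)^3$ is $f(\zeta)-t$. By \eqref{eq:support}, its real part is less than $h(p_\zeta)$ unless $(t,\zeta)=(0,\zeta_0)$. By the definition of $h$, it follows that
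$$\Phi_t(\zeta)\in\Om\ \text{ for }(t,\zeta)\ne(0,\zeta_0),\qquad\text{while}\qquad\Phi_0(\zeta_0)=p_{\zeta_0}+\la_0v\notin\Om.$$
For $0<t\le t_0$ the functions $-\log\de\circ\Phi_t$ are subharmonic, because $\Om$ is pseudoconvex. They are uniformly bounded on $\partial\Delta$, since the image of $[0,t_0]\times\partial\Delta$ is compact in $\Om$. Yet their values at $\zeta_0$ tend to $+\infty$ as $t\to0$. This contradicts the maximum principle.
\end{proof}

\subsection{Amalgamation of two charts: $n\le2$}\label{sec:amalgam}

We modify $\min(1,h_k/R)$ on a set $S$ where $h_j$ is much smaller than $h_k$. A second envelope of potentials shows that $S$ is thin in the direction $v_j$, and the H\"older condition shows that it is thin in the direction $v_k$.

\medskip\noindent
{\bf Lemma \ref{lem:amalgam} (Section \ref{sec:two}):}
Let $n\le2$, let $\Dom$ have modulus $t^\beta$, and put $\gamma=\beta/6$. For $p_0\in\Om\cap V_k'\cap\overline{V_j}$ and $0<R\le1$, there is $\Psi\in\mathcal M_{k,R}$ with $\Psi(p_0)\le C(h_j(p_0)/R)^\gamma$.

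\begin{proof}
Define $\ve$ by $h_j(p_0)=\ve^3R$. We must achieve $\Psi(p_0)\le C\ve^{\beta/2}$. The unmodified function $\Psi_0=\min(1,h_k/R)$ does this in three cases: if $\ve$ exceeds a fixed small constant, if $h_k(p_0)\le\ve R$, or if $v_j$ and $v_k$ are linearly dependent over $\CC$. In the last case $d_j=d_k$ on the overlap, so $h_k\le2h_j$. Assume that none of these cases occurs. Then $n=2$, and
$$p=p_0+zv_j+wv_k$$
defines holomorphic coordinates $(z,w)$ on $\CC^2$. Put
$$\sigma=(\ve^2R)^3,\qquad\tau=(\ve R)^3,\qquad S=\{p\in\Om:\ |z|<\ve,\ |w|<r/2,\ h_j(p)<\ve^2R,\ h_k(p)>\ve R\}.$$
Since $\ve$ is small, all points used below lie in $B(p_0,r)\subset U_j\cap B(a_k,2r_k)$. The set $S$ is open and contains $p_0$. Let $\overline S$ be its closure in $\Om$. By \eqref{eq:size},
\begin{equation}\label{eq:S}
\de\le d_j\le8\sigma\quad\text{and}\quad d_k\ge\tau\qquad\text{on }\overline S.
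\end{equation}

\emph{The variable $z$.} Let $c=1/12500$. For $p=(z,w)\in\overline S$ define
$$F(p)=\min\left\{\re\Bigl(\frac{\xi-z}{\sigma}\Bigr)^{1/3}-c\,\frac{|\xi-z|^2}{\sigma^2}+5\,\frac{|\zeta-w|^2}{\tau^2}\right\},$$
where the minimum is taken over all points $(\xi,\zeta)\notin\Om$ with
\begin{equation}\label{eq:adm}
|\xi-z|\le125\sigma,\qquad|\zeta-w|\le\tau/2.
\end{equation}
For such a point, $(z,\zeta)\in\Om$ because $d_k(p)\ge\tau$. The graph property in the direction $v_j$ then gives $\xi-z\notin(-\infty,0]$. So the cube root is defined.

Take $\zeta=w$, and let $\xi-z$ be a minimizer for $h_j(p)$. This choice is admissible by \eqref{eq:min}, and it shows that $F\le1$. For any admissible point, put $y=|\xi-z|/\sigma\le125$. The first two terms add up to at least $\frac12y^{1/3}-cy^2\ge\frac14y^{1/3}$. Hence $F\ge0$. Moreover, the expression being minimized is at least $5/4$ if either inequality in \eqref{eq:adm} is an equality. So a minimizer at $p$ remains admissible at all nearby points.

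By compactness, $F$ is lower semicontinuous on $\overline S$. For fixed $(\xi,\zeta)$, the expression being minimized becomes pluriharmonic in $(z,w)$ once we add $c|z|^2/\sigma^2-5|w|^2/\tau^2$. Since $\sigma/\tau=\ve^3$, Claim \ref{cl:touch} shows that
$$\Psi_1=|z|^2+\frac{\sigma^2}{c}F+\frac{5\ve^6}{c}\,(1-|w|^2)$$
is plurisuperharmonic on $S$. It satisfies
\begin{equation}\label{eq:psi1}
\Psi_1\ge|z|^2\ \text{ on }\overline S,\qquad\Psi_1(p_0)\le C\ve^6.
\end{equation}

\emph{The variable $w$.} Let $W$ be the projection of $S$ to the $w$-plane. It is open. If $w\in W$, then by \eqref{eq:S} the point $p_0+wv_k$ is within $\ve+8\sigma\le2\ve$ of $\Dom$. Write this point as $x+tv_k$ with $x\in v_k^\perp$. Then $x$ depends only on $\im w$, and $t-\re w$ is constant. By \eqref{eq:depth}, $|g_k(x)-t|\le C\ve^\beta$. So each horizontal line meets $W$ in a set of length at most $C\ve^\beta$, and $W$ has area at most $C\ve^\beta$. The function
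$$\Psi_2=|w|^2+\frac2\pi\int_W\log\frac1{|w-\zeta|}\,dA(\zeta)$$
is continuous in the plane and harmonic on $W$. Here $dA$ is area measure. The integrand is nonnegative for $|w|\le r/2$. With the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:psi2}
\Psi_2\ge|w|^2\ \text{ on }\overline S,\qquad\Psi_2(p_0)\le C\ve^{\beta/2}.
\end{equation}

\emph{The amalgam.} The function
$$\Theta=\frac{\Psi_1}{\ve^2}+\frac{4\Psi_2}{r^2}+\frac{h_j}{\ve^2R}+\ve$$
is positive and lower semicontinuous on $\overline S$, and plurisuperharmonic on $S$. At a point of $\overline S\setminus S$, one of the four inequalities defining $S$ is an equality. For the first three this gives $\Theta\ge1$. For the fourth it gives $\Theta\ge\ve=h_k/R$. Thus $\Theta\ge\Psi_0$ on $\overline S\setminus S$.

Let $\Psi=\min(\Psi_0,\Theta)$ on $\overline S$, and $\Psi=\Psi_0$ elsewhere in $\Om\cap U_k$. By Claim \ref{cl:touch}, $\Psi\in\mathcal M_{k,R}$. By \eqref{eq:psi1} and \eqref{eq:psi2},
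$$\Psi(p_0)\le\Theta(p_0)\le C\ve^4+C\ve^{\beta/2}+2\ve\le C\ve^{\beta/2}.$$
This proves the lemma.
\end{proof}

\section{Lower bounds: examples}\label{sec:lower}

Fix $n\ge3$ and a modulus $\omega$ with $\omega(t)/t\to\infty$ as $t\to0$. The example is built from conical versions of the worm domain of Diederich and Forn\ae ss \cite{DF2}. The more a worm winds, the smaller its index, so we insert worms with unbounded winding into one domain. The difficulty is to keep the boundary a graph. We use two transverse variables, and Runge's theorem lets us cancel the winding of each one over its own part of the annulus. Confining each worm to a very small scale then gives the modulus $\omega$.

\subsection{Construction of the domain}

Points are written $(z,w)\in\CC\times\CC^{n-1}$. Put $\mu(z)=1+|z|^2$ and
$$A=\{|\log|z||\le2\},\quad A_1=A\cap\{|\arg z|\le2\pi/3\},\quad A_2=-A_1,\quad X=A\times\{|w|\le3\}.$$
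The ambient domain is $D=\{\rho_0<0\}$, where $\rho_0=|w|^2+(\log|z|)^2-2$ is plurisubharmonic. It is bounded and has smooth boundary. For $m=1,2,\dots,\infty$ let
$$b_m=(\cos\vartheta_m,\sin\vartheta_m,0,\dots,0)\in\CC^{n-1},\qquad\vartheta_m=\frac\pi4+\frac1{100m}.$$
Put $\ell(w)=\re\langle w,b_\infty\rangle-1$. From now on $m$ is finite, and $\sigma_m=\inf_{k\ne m}|b_m-b_k|>0$.

Fix $m\ge1$. By Runge's theorem, applied to a branch of $\log z$, there are polynomials $L_1,L_2$ (depending on $m$) with $|\re L_j(z)-\log|z||\le1/m$ on $A_j$. For $0\le s\le m$ and $u\in\CC^{n-1}$ define
$$Q_s(z,u)=\re\Bigl(e^{is\log|z|}\sum_{j=1}^2b_{m,j}\,e^{-isL_j(z)}u_j\Bigr)+\ve_m\,\mu(z)|u|.$$
We also write
$$\rho_m^0(z,w)=Q_0(z,w-b_m)=\re\langle w,b_m\rangle-1+\ve_m\,\mu(z)|w-b_m|.$$
For $z\in A_j$, the coefficient of $u_j$ in $Q_s$ has argument in $[-1,1]$, so its real part is positive. Also $|b_m-b_\infty|\le1/100$. We can therefore choose $\ve_m>0$ so small that
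\begin{enumerate}
\item[(i)] $\partial Q_s/\partial\re u_j$ is bounded below by a positive constant for $z\in A_j$, $u\ne0$, $0\le s\le m$ and $j=1,2$;
\item[(ii)] $\rho_m^0-\ell$ and its gradient are bounded by $1/10$ on $X$;
\item[(iii)] $\ve_m\mu\le\sigma_m/4$ and $\ve_m\mu\,|e^{imL_1}|\le1/2$ on $A$.
\end{enumerate}
Here and below, gradients are taken away from the vertex $w=b_m$.

Now let the winding parameter $s$ grow slowly from $0$ to $m$ as $u\to0$. Take a smooth function $0\le\chi\le1$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For parameters $\kappa_m,r_m>0$ put
$$s(u)=m\,\chi\Bigl(\kappa_m\log\frac{r_m}{|u|}\Bigr),\quad s(0)=m,\qquad\rho_m(z,w)=Q_{s(w-b_m)}(z,w-b_m).$$
Then $\rho_m=\rho_m^0$ for $|w-b_m|\ge r_m$, and $\rho_m(z,w)=Q_m(z,w-b_m)$ for $w$ near $b_m$.

\begin{claim}\label{cl:block}
There are positive constants $\kappa_m,c_m,C_m$ such that, for every choice of $r_m$:
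\begin{enumerate}
\item[(a)] near each point of $\overline D$, the function $\rho_m$ is the product of a positive function and a continuous plurisubharmonic function;
\item[(b)] $\partial\rho_m/\partial\re w_j\ge c_m$ for $z\in A_j$, $j=1,2$, and $|\nabla\rho_m|\le C_m$ on $X$.
\end{enumerate}
\end{claim}

\begin{proof}
For a local branch of $\arg z$, the function $e^{-s\arg z}e^{is\log|z|}=e^{is\log z}$ is holomorphic. Hence $e^{-s\arg z}Q_s$ is the sum of a pluriharmonic function and $\ve_me^\varphi$, where
$$\varphi=-s\arg z+\log\mu(z)+\log|u|$$
is plurisubharmonic. This gives (a) near $w=b_m$.

For $u\ne0$, the Levi form of $\varphi$ vanishes only on the multiples of $(0,u)$, and $\partial\varphi$ does not vanish on that vector. So $e^{-s\arg z}Q_s$ is strictly plurisubharmonic there. By compactness, this holds uniformly for $z\in A$, $|\arg z|\le2\pi$, $|u|=1$ and $0\le s\le m$.

Let $u_0\ne0$. Since $Q_s$ is positively homogeneous of degree one in $u$,
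$$|u_0|^{-1}\rho_m(z,b_m+|u_0|u)=Q_{s(|u_0|u)}(z,u).$$
On $A\times\{1/2\le|u|\le2\}$, the right side differs from $Q_{s(u_0)}$ by $O(\kappa_m)$ in the $C^2$ norm, uniformly in $u_0$ and $r_m$. So for small $\kappa_m$ the function $e^{-s(u_0)\arg z}\rho_m$ is strictly plurisubharmonic near $(z,b_m+u_0)$. This proves (a). The same comparison, together with (i), proves (b).
\end{proof}

Finally, we use the assumption on $\omega$ to choose $r_m\le\min(1/100,\sigma_m/2)$ so small that
\begin{equation}\label{eq:rm}
(C_m/c_m)\,t\le\omega(t)\quad\text{for }0\le t\le r_m.
\end{equation}
Let $\Om'$ be the interior of $D\cap\bigcap_{m\ge1}\{\rho_m<0\}$. By (a), each set $D\cap\{\rho_m<0\}$ is locally pseudoconvex, hence pseudoconvex. The interior of an intersection of pseudoconvex open sets is pseudoconvex. So $\Om'$ is pseudoconvex. For both facts see \cite[\S2.6]{Ho}.

\begin{claim}\label{cl:graph}
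The set $\Om'$ has finitely many components, and the boundary of each has modulus $\omega$.
\end{claim}

\begin{proof}
Let $q=(z_0,w_0)\in\partial\Om'$. We show that near $q$ the set $\Om'$ is the region below a graph of modulus $\omega$.

Suppose first that $|w_0-b_\infty|\ge1/10$. On a neighborhood of $q$ we then have $\rho_m=\rho_m^0$ for all $m\ge1$. If $\ell(w_0)<-1/5$, then by (ii) the sets $\Om'$ and $D$ agree near $q$. Otherwise $\re\langle w_0,b_\infty\rangle\ge4/5$, while $|w_0|\le\sqrt2$. By (ii), all the functions $\rho_m$, $m\ge0$, are uniformly Lipschitz near $q$ and increase at rate at least $1/3$ in the direction $(0,w_0/|w_0|)$. The same holds for their supremum. So $\Om'$ is the region below a Lipschitz graph near $q$.

Now suppose that $|w_0-b_\infty|<1/10$. Choose $j$ with $z_0$ in the interior of $A_j$. Let $t=\re w_j$, let $x$ denote the remaining real coordinates, and write $q=(x_0,t_0)$. Let $x$ range over a small ball centered at $x_0$, independent of $m$. For $m\ge1$, both $\rho_m$ and $\rho_m^0$ are strictly increasing in $t$. They agree at $t=t_0\pm1$, and by (ii) they change sign between these values. Call their zeros $g_m(x)$ and $g_m^0(x)$.

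By (b), $g_m$ is Lipschitz with constant $C_m/c_m$. By (ii), $g_m^0$ is Lipschitz with constant $2$. For fixed $x$, the functions $\rho_m$ and $\rho_m^0$ agree outside an interval of length at most $2r_m$. Their zeros therefore coincide or both lie in that interval, so $|g_m-g_m^0|\le2r_m$. With $y=|x-x'|\le1$, we get
$$|g_m(x)-g_m(x')|\le\min\bigl((C_m/c_m)\,y,\ 2y+2r_m\bigr).$$
If $y\le r_m$, this is at most $\omega(y)$ by \eqref{eq:rm}. If $y\ge r_m$, it is at most $4y\le4\omega(y)/\omega(1)$. These bounds do not depend on $m$, so $g=\inf_{m\ge1}g_m$ has modulus $\omega$.

If $q\in D$, then $\Om'=\{t<g(x)\}$ near $q$. If $q\in\partial D$, then $\partial\rho_0/\partial t=2t>1$ near $q$. So $D$ is locally $\{t<g_0(x)\}$ with $g_0$ smooth, and we replace $g$ by $\min(g,g_0)$.

In particular, every boundary point has a neighborhood whose intersection with $\Om'$ is connected. Finitely many of these neighborhoods cover $\partial\Om'$, and every component meets one of them. So there are finitely many components, and each agrees with $\Om'$ near its own boundary.
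\end{proof}

\subsection{Proof of the lower bound in the case $n\ge3$}

We now find analytic half-strips in $\Om'$ that approach the boundary at an arbitrarily fast exponential rate. Put $\Sigma=\{\zeta=x+iy:\ x\le0,\ |y|\le1/2\}$.

\begin{claim}\label{cl:strip}
For each $m\ge1$ there are an entire map $\Phi_m:\CC\to\CC^n$ and a constant $N_m$ such that $\Phi_m(\Sigma)\subset\Om'$ and $\dist(\Phi_m(x),\partial\Om')\le N_me^{mx}$ for $x\le0$.
\end{claim}

\begin{proof}
First we check that the other constraints are inactive near $w=b_m$. Let $k\ge1$ and $k\ne m$. If $|w-b_m|<\sigma_m/2$, then $|w-b_k|>|b_m-b_k|/2\ge r_k$, so $\rho_k=\rho_k^0$ there. By (iii), for $z\in A$,
$$\rho_k(z,b_m)=-\tfrac12|b_m-b_k|^2+\ve_k\,\mu(z)|b_m-b_k|\le-\tfrac14|b_m-b_k|^2\le-\tfrac14\sigma_m^2.$$
The functions $\rho_k^0$ are uniformly Lipschitz by (ii). Hence, for some $\tau_m>0$, the set $\Om'$ contains the open set
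$$\{(z,b_m+u):\ |\log|z||<3/4,\ |u|<\tau_m,\ Q_m(z,u)<0\}.$$

For a small $a>0$, define $\Phi_m(\zeta)=(z,b_m+u)$ by
$$z=e^{i\zeta},\qquad u=\bigl(-a\,e^{m\zeta}e^{imL_1(z)},0,\dots,0\bigr).$$
On $\Sigma$ we have $\log|z|=-y$ and $|u|\le a\,e^{mx}\max_A|e^{imL_1}|<\tau_m$. Since $b_{m,1}>1/2$, condition (iii) gives
$$Q_m(z,u)=a\,e^{mx}\bigl(-b_{m,1}+\ve_m\,\mu(z)|e^{imL_1(z)}|\bigr)<0.$$
So $\Phi_m(\Sigma)\subset\Om'$. The point $(z,b_m)$ is not in $\Om'$, because $\rho_m$ vanishes there. Thus the distance from $\Phi_m(\zeta)$ to $\partial\Om'$ is at most $|u|$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:rate} for $n\ge3$}]
By Claim \ref{cl:graph}, some component $\Om$ of $\Om'$ contains $\Phi_m(\Sigma)$ for infinitely many $m$. It is a bounded pseudoconvex domain whose boundary has modulus $\omega$.

Let $H$ be positive and plurisuperharmonic on $\Om$, with $H\le C\de^\eta$ for some $\eta\ge0$. Fix one of these $m$. The function $H\circ\Phi_m$ is positive and superharmonic near $\Sigma$, so it is at least some $c>0$ on the segment $\Sigma\cap\{x=0\}$. The harmonic function $c\,e^{\pi x}\cos\pi y$ vanishes on the horizontal sides of $\Sigma$ and tends to $0$ as $x\to-\infty$. By the minimum principle it lies below $H\circ\Phi_m$ on $\Sigma$. With Claim \ref{cl:strip}, this gives
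$$c\,e^{\pi x}\le H(\Phi_m(x))\le CN_m^\eta\,e^{\eta mx}\qquad\text{for all }x\le0.$$
Hence $\eta\le\pi/m$. This holds for infinitely many $m$, so $\eta=0$. Therefore $\alpha(\Om)=0$.
\end{proof}

\end{document}
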